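\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{remark}
\newtheorem{eg}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HH}{\mathcal H_1}
\newcommand{\I}{\mathcal I}
\newcommand{\tree}{\mathcal T}

\begin{document}

\title[$5$-manifolds with free fundamental group]{The classification of closed $5$-manifolds with free fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all closed smooth or topological $5$-manifolds with free fundamental group, with no hypothesis on $\pi_2$ or on orientability. The invariants are the Postnikov $2$-type, the first two Stiefel--Whitney classes, the image of the fundamental class, and the Kirby--Siebenmann class. We determine which values these invariants take, and which isomorphisms between them are induced by diffeomorphisms or homeomorphisms. This extends the theorem of Kreck and Su on oriented manifolds with torsion free $\pi_2$, and settles the realization problem which they left open.
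\end{abstract}

\maketitle

\section{Introduction}

Closed simply connected $5$-manifolds were classified by Smale \cite{Smale} and Barden \cite{Barden}. Their work gives a complete invariant, lists its values, and says which isomorphisms of the invariant come from diffeomorphisms. Most of it concerns the torsion in $\pi_2$, since without torsion only connected sums of $S^3$-bundles over $S^2$ remain. For free fundamental groups, Kreck and Su \cite{KS} classified the oriented manifolds whose $\pi_2$ is torsion free as an abelian group. Their invariant, the generalized Milnor pairing, records the rational cup product of the universal cover. They found its values when $H_2(M;\Z)=0$, and when $\pi_1=\Z$ and $\pi_2$ is a finitely generated group, and left the general case open. We know of no more general classification for these groups.

In this paper we treat all closed $5$-manifolds with free fundamental group. In the presence of torsion the generalized Milnor pairing does not even determine the homotopy type (Example \ref{eg:milnor}), so we use a finer invariant. Put $\pi=\pi_1(M)$, $A=\pi_2(M)$, $\omega=w_1(M)\colon\pi\to\{\pm1\}$ and $w=w_2(\wt M)\colon A\to\Z/2$. Since $\pi$ is free, the Postnikov $2$-type of $M$ is $P=E\pi\times_\pi K(A,2)$. Let $z\in H_5(P;\Z^\omega)$ be the image of the fundamental class. We call $(\pi,\omega,A,w,z)$ the \emph{fundamental datum} of $M$. The Kirby--Siebenmann class $KS(M)$ is regarded, by duality, as an element of $H_1(\pi;\Z/2)$. Orientable manifolds are oriented, and diffeomorphisms and homeomorphisms between them preserve the orientation.

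\begin{theorem}\label{thm:class}
Two closed smooth $5$-manifolds with free fundamental group are diffeomorphic if and only if their fundamental data are isomorphic. Two closed topological $5$-manifolds with free fundamental group are homeomorphic if and only if there is an isomorphism of their fundamental data which respects $KS$.
\end{theorem}

Theorem \ref{thm:main} below also says which isomorphisms are realized. When $\pi$ has rank at least two and $A$ has $2$-torsion, this is governed by a secondary invariant, and some isomorphisms are not realized (Example \ref{eg:secondary}). Manifolds bounded by copies of $S^1\times S^3$ are covered by Corollary \ref{cor:boundary}.

\smallskip

Next we describe the values of the invariant. Let $\pi$ be free on $g_1,\dots,g_n$, let $\omega\colon\pi\to\{\pm1\}$ be a homomorphism, and let $A$ be a module over $\Lambda=\Z[\pi]$. Let $w\in\Hom_\Lambda(A,\Z/2)=H^2(P;\Z/2)$ and $z\in H_5(P;\Z^\omega)$. The Wang sequence sends $z$ to classes $\sigma_1,\dots,\sigma_n\in H_4(K(A,2))$. Evaluating cup products on $\sigma_i$ gives a symmetric form $I_i$ of finite rank on $\Hom(A,\Q)$. Let $s_i$ be its signature.

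\begin{theorem}\label{thm:real}
The tuple $(\pi,\omega,A,w,z)$ is the fundamental datum of a closed topological $5$-manifold if and only if
\begin{itemize}
\item[(F)] $A$ is a finitely presented $\Lambda$-module;
\item[(W)] $\langle Sq^2x+w\cup x,z\rangle=0$ for all $x\in H^3(P;\Z/2)$;
\item[(D)] $\cap\, z\colon H^2(P;V)\to H_3(P;V^\omega)$ is onto for every $\Lambda$-module $V$.
\end{itemize}
Suppose these conditions hold. If $w\neq0$, every element of $H_1(\pi;\Z/2)$ is the Kirby--Siebenmann class of such a manifold. If $w=0$, the $s_i$ are divisible by $8$ and $KS=\sum_i(s_i/8)[g_i]$. In particular, the datum belongs to a smooth manifold if and only if $w\ne0$ or all $s_i$ are divisible by $16$.
\end{theorem}

The class $z$ and the conditions (W) and (D) can be written in terms of matrices over $\Lambda$; see \eqref{eq:cycle}, \eqref{eq:wu} and Lemma \ref{lem:stable}. For torsion free $A$ the class $z$ is equivalent to the generalized Milnor pairing (Remark \ref{rem:KS}), so Theorem \ref{thm:real} determines the values of that pairing.

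As the fundamental datum is a homotopy invariant, we obtain a rigidity theorem.

\begin{theorem}\label{thm:rigid}
Let $f\colon M_0\to M_1$ be a homotopy equivalence of closed $5$-manifolds with free fundamental group, preserving the orientation if there is one. If the manifolds are smooth, some diffeomorphism induces the same map on $\pi_1$ as $f$. If they are topological and $f$ respects $KS$, which is automatic when $w_2=0$, some homeomorphism does.
\end{theorem}

Thus all these manifolds with $w_2=0$ are Borel manifolds in the sense of \cite{KL}. For spin manifolds with torsion free $\pi_2$ this is \cite[Remark 2]{KS}.

Section 2 defines the invariants and states the main theorem, which is proved in Section 3. Section 4 contains the proofs of Theorems \ref{thm:real} and \ref{thm:rigid}. The two examples are in the Appendix.

\begin{remark}
The plan of the uniqueness proof is that of \cite{KS}: one applies modified surgery \cite{Kreck} over the normal $2$-type and uses the Wang sequence. To deal with torsion we compute bordism relative to a free module mapping onto $A$. The group $Q(A,w)$ which results is a derived functor in the manner of Dold and Puppe \cite{DP}. Its elements are represented by symmetric structures in the sense of Ranicki \cite{Ranicki}, subject to a Wu condition like the one in Weiss's theory \cite{Weiss}.

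The fundamental class in the $2$-type was used in dimension four by Hambleton and Kreck \cite{HK}. The general homotopy classification of Baues and Bleile \cite{BB} requires the $3$-type in dimension five. Our treatment of (D) by stable module theory \cite{AB} is modelled on Turaev's realization theorem for Poincar\'e $3$-complexes \cite{Turaev}, which was extended in \cite{BBH} to $m$-dimensional complexes with $(m-2)$-connected universal cover.
\end{remark}

\section{The invariants and the statement of the main theorem}

The manifolds to be classified are connected and carry a base point with a local orientation, and equivalences preserve both. For non-orientable manifolds this does not affect the classification. We use transversality and surgery for topological manifolds as provided by \cite{KiS,FQ}.

Let $\pi$ be free on $g_1,\dots,g_n$, with $n\geq0$, and let $\tree=E\pi$ be its Cayley tree. We label the oriented edges so that those at the base vertex are the $e_i$ (outgoing) and the $g_ie_i$ (incoming). The ring $\Lambda$ has the involution $\bar g=\omega(g)g^{-1}$, and $\varepsilon\colon\Lambda\to\Z/2$ is the augmentation. Tensor products are over $\Z$ with the diagonal action, and $T$ interchanges the factors. For a $\Lambda$-module $V$, let $\HH(V)$ and $V_\pi$ be the kernel and the cokernel of
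$$V^n\to V,\qquad (v_i)\mapsto\sum_i(\omega(g_i)g_i-1)v_i .$$
These are $H_1(\pi;V^\omega)$ and $H_0(\pi;V^\omega)$, and there is no higher homology. Hence $\HH$ is left exact, and
\begin{equation}\label{eq:vanish}
\HH(V)=0\quad\text{if $V$ embeds in a free module over $\Lambda$ or over $\Lambda/2$.}
\end{equation}

Let $K(A)$ be the functorial model of $K(A,2)$, and put $P(A)=\tree\times_\pi K(A)$. For a manifold $M$ with $\pi_1=\pi$, every $\Lambda$-map $\pi_2(M)\to A$ is induced by a map $M\to P(A)$ over $B\pi$, unique up to homotopy, because $H^2(\pi;A)=H^3(\pi;A)=0$. So the fundamental datum is well defined. An \emph{isomorphism} $(\alpha,\beta)$ of data consists of an isomorphism $\alpha$ of the groups and an $\alpha$-equivariant isomorphism $\beta$ of the modules, which together preserve $\omega$, $w$ and $z$.

\smallskip

We now refine the class $z$. A \emph{two-term complex} is a $\Lambda$-map $d\colon R_1\to R_0$ with $R_0$ free over $\Lambda$ and $R_1$ free over $\Z$. We view it as a chain complex $C$ in degrees $3$ and $2$, and call it \emph{finite} if both modules are finitely generated and free over $\Lambda$. Let $K(d)$ be the realization of the simplicial abelian group associated with $C$, and put $P(d)=\tree\times_\pi K(d)$. For a CW complex $X$ with fundamental group $\pi$, homotopy classes of maps $X\to P(d)$ over $B\pi$ correspond to homotopy classes of chain maps $C_*(\wt X)\to C$. The identity of $P(d)$ gives the \emph{tautological} chain map.

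For a free abelian group $R$, let $\Gamma(R)\subset R\otimes R$ be the group of symmetric tensors. The diagonal identifies $H_4(K(R))$ with $\Gamma(R)$, and the odd homology of $K(R)$ vanishes. Let $\diag\colon\Gamma(R)\to R/2$ be the homomorphism $x\otimes x\mapsto x$. Given a two-term complex $d$ and a $\Lambda$-map $w\colon\coker d\to\Z/2$, put
$$D(d)=\frac{\Gamma(R_1)\oplus(R_1\otimes R_0)}{\{(\xi+T\xi,\,-(1\otimes d)\xi):\xi\in R_1\otimes R_1\}},$$
and define $\partial\colon D(d)\to\Gamma(R_0)$ and $\mu\colon D(d)\to R_1/2$ by
$$\partial(\psi,\varphi)=(d\otimes d)\psi+(1+T)(d\otimes1)\varphi,\qquad
\mu(\psi,\varphi)=\diag\psi+(1\otimes w)\varphi .$$
The map $\mu$ is onto. Its kernel $D_w(d)$ is mapped by $\partial$ into
$$\Gamma_w(R_0)=\{\tau\in\Gamma(R_0):\diag\tau=(1\otimes w)\tau\}.$$
Since $\Gamma(R_0)/\Gamma_w(R_0)$ embeds in $R_0/2$, the map $\Gamma_w(R_0)_\pi\to\Gamma(R_0)_\pi$ is injective by \eqref{eq:vanish}. We define
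$$Q(d,w)=\ker\big(\partial\colon D_w(d)_\pi\to\Gamma_w(R_0)_\pi\big).$$
Given a module $A$, write $A=R/N$ with $R$ free, let $\iota\colon N\to R$ be the inclusion, and put
$$Q(A,w)=Q(\iota,w).$$
This is a functor of $(A,w)$ by Lemma \ref{lem:functor}. Lemma \ref{lem:homology} provides a natural map $\rho\colon Q(A,w)\to H_5(P(A);\Z^\omega)$.

For finite $d$ these groups have a description by matrices. Pass to right modules by $xg=g^{-1}x$, write elements as columns, and let $*$ be the conjugate transpose. Then $y\otimes x\mapsto yx^*$ identifies $(R_1\otimes R_0)_\pi$ with $\Hom_\Lambda(R_0^*,R_1)$. Using \eqref{eq:vanish}, one sees that $\Gamma(R_1)_\pi$ becomes the group of hermitian matrices and that $D_w(d)_\pi$ embeds in $D(d)_\pi$. So $Q(d,w)$ consists of the pairs of matrices $\psi=\psi^*\colon R_1^*\to R_1$ and $\varphi\colon R_0^*\to R_1$ with
\begin{gather}
d\psi d^*+d\varphi+\varphi^*d^*=0,\label{eq:cycle}\\
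\varepsilon(v^*\psi v)=w(\varphi^*v)\quad\text{for all }v\in R_1^*,\label{eq:wu}
\end{gather}
modulo the pairs $(\xi+\xi^*,-\xi d^*)$. A chain map $f=(f_1,f_0)$ sends $(\psi,\varphi)$ to $(f_1\psi f_1^*,f_1\varphi f_0^*)$.

We write $C^\dagger$ for the dual complex $C^{5-*}$. For finite $d$ it is the two-term complex $d^*\colon R_0^*\to R_1^*$, and $f^\dagger=(f_0^*,f_1^*)$. By \eqref{eq:cycle} a pair $(\psi,\varphi)$ defines a chain map
\begin{equation}\label{eq:Phi}
\Phi=(\varphi,\,-\varphi^*-d\psi)\colon C^\dagger\to C,
\end{equation}
and $\psi$ gives a homotopy $\Phi^\dagger\simeq-\Phi$.

Now let $M$ be a closed $5$-manifold with datum $(\pi,\omega,A,w,z)$. By Lemma \ref{lem:middle}, the part of $C_*(\wt M)$ in degrees $2$ and $3$ splits off, up to homotopy, as a finite two-term complex $d$ with cokernel $A$. The projection defines a map $M\to P(d)$, and the image of $[M]$ lies in the subgroup $Q(d,w)$ of $H_5(P(d);\Z^\omega)$. We denote its image in $Q(A,w)$ by $\theta(M)$. It is a homotopy invariant, and $\rho\,\theta(M)=z$.

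\begin{theorem}\label{thm:main}
Let $M_0$ and $M_1$ be closed smooth (or topological) $5$-manifolds with free fundamental group of rank $n$. Let $(\alpha,\beta)$ be an isomorphism of their fundamental data (respecting $KS$).
\begin{itemize}
\item[(a)] $(\alpha,\beta)$ is induced by a diffeomorphism (homeomorphism) if and only if it maps $\theta(M_0)$ to $\theta(M_1)$.
\item[(b)] There is always an isomorphism $(\alpha,\beta')$ with $2(\beta'-\beta)=0$ which is so induced.
\item[(c)] If $n\le1$, or if $\pi_2$ has no element of order two, then $(\alpha,\beta)$ itself is so induced.
\end{itemize}
\end{theorem}

Theorem \ref{thm:class} follows from (b). There is also a version with boundary. If $\partial M$ is identified with $k$ numbered copies of $S^1\times S^3$, let $\widehat M$ be obtained by gluing in $k$ copies of $S^1\times D^4$.

\begin{corollary}\label{cor:boundary}
Let $M_0$ and $M_1$ be compact smooth (or topological) $5$-manifolds with free fundamental group, each bounded by $k$ numbered copies of $S^1\times S^3$. The following are equivalent.
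\begin{itemize}
\item[(i)] There is a diffeomorphism (homeomorphism) $M_0\to M_1$ which maps the $j$-th boundary component to the $j$-th by a linear bundle map over $S^1$, for every $j$.
\item[(ii)] There is an isomorphism of the data of $\widehat M_0$ and $\widehat M_1$ (respecting $KS$) which preserves the conjugacy class of the $j$-th boundary circle, for every $j$.
\end{itemize}
\end{corollary}

\begin{remark}\label{rem:KS}
Suppose that $A$ is torsion free, and hence a direct limit of free abelian groups. Then $H_5(K(A))=0$ and $H_4(K(A))$ is torsion free, so $z$ is determined by the forms $I_1,\dots,I_n$. These are equivalent to the generalized Milnor pairing by \cite[Lemma 1]{KS}. Thus Theorem \ref{thm:main} and Corollary \ref{cor:boundary} contain the classification theorem of Kreck and Su.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

The first three lemmas justify the definition of $\theta(M)$.

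\begin{lemma}\label{lem:homology}
Let $d$ be a two-term complex and $w\colon\coker d\to\Z/2$ a $\Lambda$-map.
\begin{itemize}
\item[(a)] The pair $(K(d),K(R_0))$ is $2$-connected, and its homology groups in degrees $3,4,5$ are naturally $R_1$, $0$, $D(d)$. On $D(d)$, the boundary map is $\partial$ and the dual of $Sq^2+w$ is $\mu$.
\item[(b)] $H_5(P(d);\Z^\omega)=\ker(\partial\colon D(d)_\pi\to\Gamma(R_0)_\pi)$. The image of the resulting map $\rho\colon Q(d,w)\to H_5(P(d);\Z^\omega)$ consists of the classes satisfying \textup{(W)}. Its kernel is the image of the connecting map $\delta\colon\HH(R_1/2)\to D_w(d)_\pi$. In particular, $\rho$ is injective for finite $d$.
\item[(c)] For finite $d$, the cap product with the class $(\psi,\varphi)$, composed with the tautological map and its dual, is the map $\Phi$ of \eqref{eq:Phi}, up to homotopy and the usual sign conventions.
\end{itemize}
\end{lemma}

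\begin{proof}
(a) This is a statement about homomorphisms of free abelian groups. Consider the principal fibration $K(R_0)\to K(d)\to K(R_1,3)$, and recall that $H_4(K(R_1,3))=0$. The Serre spectral sequence relative to the fibre gives the groups up to degree $4$, and a natural exact sequence
$$H_6(K(R_1,3))\to R_1\otimes R_0\to H_5(K(d),K(R_0))\to H_5(K(R_1,3))\to0 .$$
Its second map is the Pontryagin product.

Let $d'\colon R_1\to R_0\oplus R_1$ be the inclusion of the second summand. It maps to $d$ by the identity of $R_1$ and by $(1,d)\colon R_0\oplus R_1\to R_0$. Since $K(d')\simeq K(R_0)$, the boundary map identifies $H_5(K(d'),K(R_0\oplus R_1))$ with
$$\ker\big(\Gamma(R_0\oplus R_1)\to\Gamma(R_0)\big)=\{\psi+\varphi+T\varphi:\psi\in\Gamma(R_1),\ \varphi\in R_1\otimes R_0\}.$$
The exact sequences for $d'$ and $d$ have the same outer terms. The map between their second terms is onto, and its kernel is generated by the elements $y\otimes(y'-dy')$ with $y,y'\in R_1$. Hence $\Gamma(R_1)\oplus(R_1\otimes R_0)$ maps onto $H_5(K(d),K(R_0))$, with kernel generated by the Pontryagin products $(1+T)(y\otimes(y'-dy'))$. These are the defining relations of $D(d)$.

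By naturality it suffices to check the two formulas for $d'$. The first is clear. For the second, the boundary map embeds the relative group $R_1/2$ in $H_2(K(R_0\oplus R_1);\Z/2)$ and commutes with the dual of $Sq^2+w$. On $\Gamma(R_0\oplus R_1)$ this dual is $\tau\mapsto\diag\tau+(1\otimes w)\tau$. As $w$ vanishes on $R_1$, its value on $\psi+\varphi+T\varphi$ is $\mu(\psi,\varphi)$.

(b) The Wang sequence and \eqref{eq:vanish} give, with coefficients $\Z^\omega$,
$$H_5(P(R_0))=0,\quad H_4(P(R_0))=\Gamma(R_0)_\pi,\quad H_5(P(d),P(R_0))=D(d)_\pi .$$
This proves the first assertion. They also give $H_3(P(R_0);\Z/2)=0$, so that $H_3(P(d);\Z/2)$ embeds in $H_3(P(d),P(R_0);\Z/2)=(R_1/2)_\pi$. By (a), a class therefore satisfies (W) exactly when $\mu$ sends it to zero in $(R_1/2)_\pi$. The rest follows from the exact sequence
$$\HH(R_1/2)\xrightarrow{\ \delta\ }D_w(d)_\pi\to D(d)_\pi\to(R_1/2)_\pi .$$

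(c) The diagonal and the tautological map give a natural homomorphism $D(d)\to H_5(C\otimes C,R_0\otimes R_0)$ which commutes with the boundary maps. For $d'$ the boundary map of the target is injective, so $(\psi,\varphi)$ must go to $\varphi+T\varphi+(d'\otimes1)\psi$. By naturality the same formula holds for $d$. After taking coinvariants, its components are the matrices $\varphi$ and $\varphi^*+d\psi$.
\end{proof}

Since $P(\iota)\to P(A)$ is a homotopy equivalence, part (b) defines $\rho$ on $Q(A,w)$.

\begin{lemma}\label{lem:functor}
The group $Q(A,w)$ is independent of the choice of $R$, and is functorial for maps preserving $w$. If $d$ is a finite two-term complex with cokernel $A$, then $Q(d,w)\to Q(A,w)$ is onto. Its kernel is generated by the pairs $(w(x)yy^*,yx^*)$ with $y\in\ker d$ and $x\in R_0$, where $w(x)\in\{0,1\}$.
\end{lemma}

\begin{proof}
A map $R/N\to R'/N'$ preserving $w$ lifts to $f\colon R\to R'$, and any other lift is $f+k$ with $k\colon R\to N'$. Define
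$$h\colon\Gamma_w(R)\to D_{w'}(\iota'),\qquad h(\tau)=((k\otimes k)\tau,(k\otimes f)\tau).$$
For $\xi\in N'\otimes N'$ we have $(\xi+T\xi,0)=(0,\xi)=(0,T\xi)$ in $D(\iota')$. With these relations, both $((f+k)_*-f_*)(\psi,\varphi)$ and $h(\psi+\varphi+T\varphi)$ reduce to
$$\big((k\otimes k)\psi,\ (k\otimes f)\psi+(k\otimes k+k\otimes f+f\otimes k)\varphi\big).$$
So $(f+k)_*-f_*=h\partial$, which vanishes on $Q(\iota,w)$. This proves the first assertion.

For the second take $R=R_0$ and $N=d(R_1)$. As an abelian group $R_1=N\oplus\ker d$, so $D_w(d)\to D_w(\iota)$ is onto. For $y\in\ker d$ and $y'\in R_1$, the relation for $\xi=y'\otimes y$ reads $(y\otimes y'+y'\otimes y,0)=0$. Hence each element of the kernel of $D(d)\to D(\iota)$ is a sum of elements $(w(x)y\otimes y,y\otimes x)$ and of one element $(y_0\otimes y_0,0)$, with $y,y_0\in\ker d$. If it lies in $D_w(d)$, then $y_0\in2\ker d$, and the last summand is zero. Now take coinvariants.
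\end{proof}

We shall use the following fact twice. A bounded complex of finitely generated projective $\Lambda$-modules, with no homology below degree $2$ and no cohomology above degree $3$ for any coefficients, is homotopy equivalent to a finite two-term complex. Indeed, contractible summands can be split off at both ends, and finitely generated projective $\Lambda$-modules are free \cite{Bass}. Put $G=C_*(\tree)$.

\begin{lemma}\label{lem:middle}
Let $M$ be a closed $5$-manifold with fundamental group $\pi$. Then $C_*(\wt M)\simeq G\oplus E\oplus G^\dagger$, where $E$ is a finite two-term complex $d$ with cokernel $\pi_2(M)$. The image of $[M]$ in $H_5(P(d);\Z^\omega)$ lies in $Q(d,w)$, and the associated map $\Phi\colon E^\dagger\to E$ is a homotopy equivalence. The class $\theta(M)$ is independent of the splitting and is preserved by homotopy equivalences.
\end{lemma}

\begin{proof}
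The map $M\to B\pi$ has a section up to homotopy, so $C_*(\wt M)\simeq G\oplus C'$ with $C'$ in degrees $\geq2$. By duality $C_*(\wt M)\simeq G^\dagger\oplus C'^\dagger$, with $G^\dagger$ in degrees $4,5$ and $C'^\dagger$ in degrees $\le3$. There are no nonzero chain maps between $G$ and $G^\dagger$. Thus $G$ is a retract of $C'^\dagger$, and the fact above applies to its complement $E$.

The three summands occupy disjoint sets of degrees. So the duality equivalence is diagonal, and $\Phi$ is an equivalence by Lemma \ref{lem:homology}(c). Since $H^2(\pi;\Z/2)=0$, we have $w_1(M)^2=0$, and the second Wu class of $M$ is $w_2(M)$. Hence the image of $[M]$ satisfies (W), and it lies in $Q(d,w)$ by Lemma \ref{lem:homology}(b).

If $E_1$ comes from another splitting, then for degree reasons the projection to $E_1$ factors up to homotopy through the projection to $E$. So the two images of $[M]$ correspond under a chain map which is the identity on $\pi_2(M)$, and Lemma \ref{lem:functor} applies. The same argument applies to a homotopy equivalence.
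\end{proof}

Next we show that automorphisms of $\pi_2$ absorb the difference between $\theta$ and $z$. Let $A[2]=\{a\in A:2a=0\}$.

\begin{lemma}\label{lem:shear}
Let $M$ have datum $(\pi,\omega,A,w,z)$, and let $\theta'\in Q(A,w)$ satisfy $\rho\theta'=z$. Then $\theta'=\gamma_*\theta(M)$ for an automorphism $\gamma$ of $(A,w)$ with $2(\gamma-1)=0$. If $n\leq1$ or $A[2]=0$, then $\theta'=\theta(M)$.
\end{lemma}

\begin{proof}
For $a,a'\in A[2]$ choose lifts $x,x'\in R$, and write $\dot x$ for $2x$ regarded as an element of $N$. In $D(\iota)$ put
$$q(a)=(\dot x\otimes\dot x,\,-\dot x\otimes x),\qquad a\wedge a'=(0,\ \dot x\otimes x'-\dot x'\otimes x).$$
The defining relations show that both expressions vanish for $x\in N$, and that
\begin{equation}\label{eq:q}
q(a+a')=q(a)+q(a')+a\wedge a' .
\end{equation}
So they are independent of the lifts, and $2q(a)=0$. They are natural and are killed by $\partial$. Under the isomorphism $A[2]\cong\ker(N/2\to R/2)$ given by $a\mapsto\dot x$, we have $\mu q(a)=(1+w(a))a$.

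Let $U\subset A[2]$ be the submodule of elements killed by every $\Lambda$-map $A\to\Lambda/2$. We claim that $w(U)=0$, and that for $a,a'\in U$ there is an automorphism $\gamma$ of $(A,w)$ with
\begin{equation}\label{eq:claim}
\gamma|_U=1,\qquad(\gamma-1)A\subset U,\qquad\gamma_*\theta(M)=\theta(M)+a\wedge a'.
\end{equation}

Take $d$ and $(\psi,\varphi)$ from Lemma \ref{lem:middle}. The Bockstein $H_3(E\otimes\Z/2)\to A[2]$ is onto and $\Phi$ is an equivalence. So there are $r\in R_0^*$ and $v\in R_1^*$ with $d^*r=2v$ such that, on putting
$$y=\varphi r,\qquad x=-(\varphi^*+d\psi)v,$$
we have $dy=2x$ and $x$ represents $a$. Since $r^*d=2v^*$, the row $r^*$ defines a map $A\to\Lambda/2$. It kills $a$, so $r^*x=2\lambda$ for some $\lambda\in\Lambda$. From $2v^*y=r^*dy=2r^*x$ we get $v^*y=2\lambda$. From $r^*x=-y^*v-2v^*\psi v$ we then get $v^*\psi v=-\lambda-\bar\lambda$. By \eqref{eq:wu},
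$$w(a)=w(\varphi^*v)=\varepsilon(v^*\psi v)=0 .$$

Choose $x'$ representing $a'$, and $y'$ with $dy'=2x'$. Then $f_1=1+y'v^*$ and $f_0=1+x'r^*$ form a chain map. The induced map $\gamma$ of $A$ is an involution which preserves $w$ and has the first two properties in \eqref{eq:claim}. With $\xi=y'v^*\psi-y'\lambda y'^*$ we compute
\begin{align*}
f_1\psi f_1^*-\psi&=y'v^*\psi+\psi vy'^*-y'(\lambda+\bar\lambda)y'^*=\xi+\xi^*,\\
f_1\varphi f_0^*-\varphi&=y'v^*\varphi+yx'^*+2y'\lambda x'^*=-\xi d^*+yx'^*-y'x^* .
\end{align*}
The pair $(0,yx'^*-y'x^*)$ maps to $a\wedge a'$ in $Q(A,w)$, which proves the claim.

By Lemma \ref{lem:homology}(b), $\theta'-\theta(M)$ lies in $\delta\HH(N/2)$, and $\HH(N/2)=\HH(A[2])$ by \eqref{eq:vanish}. Let $(a_i)\in\HH(A[2])$. All $a_i$ lie in $U$, because $\HH(\Lambda/2)=0$. Hence $\mu q(a_i)=a_i$, and
$$\delta((a_i))=\sum_i\big(q(g_ia_i)+q(a_i)\big),\qquad\text{where}\quad\sum_i(g_ia_i+a_i)=0 .$$
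This vanishes if $n\le1$ or $A[2]=0$. In general, by \eqref{eq:q}, it is a sum of terms $a\wedge a'$ with $a,a'\in U$. The automorphisms in \eqref{eq:claim} fix all such terms, so a composite of them maps $\theta(M)$ to $\theta'$.
\end{proof}

Given a closed $5$-manifold $Y$ with a map to $B\pi=\tree/\pi$, make the map transverse to the midpoints of the edges. Let $F_e$ be the preimage of the midpoint of $e$ in the induced cover of $Y$, and put $F_i=F_{e_i}$. We orient the $F_e$ so that the piece lying over a vertex has as its boundary the incoming minus the outgoing ones. The Wang maps, in homology and in bordism, send $[Y]$ to $([F_i])_i$. The next lemma is due to Novikov \cite{Novikov}; see also \cite[Lemma 2]{KS}. We prove it in the form needed here.

\begin{lemma}\label{lem:sign}
Let $Y=Y_+\cup Y_-$ be an oriented $5$-manifold, possibly non-compact, where $Y_+$ and $Y_-$ meet in their common compact boundary $F$. Then the form $\langle x\cup y,[F]\rangle$ on $H^2(Y;\Q)$ has signature $\sgn F$. In particular, $\sgn F_i=s_i$ for a closed $5$-manifold with fundamental group $\pi$.
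\end{lemma}

\begin{proof}
Use rational coefficients. The kernels $J_\pm$ of $H_2(F)\to H_2(Y_\pm)$ are isotropic. By the Mayer--Vietoris sequence, $J=J_++J_-$ is the kernel of $H_2(F)\to H_2(Y)$. So the image of $H^2(Y)$ in $H^2(F)$ is Poincar\'e dual to $J^\perp$. The form on $J$ descends to $J/(J_+\cap J_-)$, where the map which is $\pm1$ on $J_\pm$ reverses its sign. Thus $\sgn J=0$, and $\sgn J^\perp=\sgn F-\sgn J=\sgn F$.
\end{proof}

We turn to bordism. Let $B(d)$ be the homotopy pullback of
$$P(d)\xrightarrow{(\omega,w)}K(\Z/2,1)\times K(\Z/2,2)\xleftarrow{(w_1,w_2)}BO,$$
with $BTop$ in place of $BO$ in the topological case. The fibre of $B(d)\to P(d)$ is $3$-connected. The space $B=B(\iota)$ is the normal $2$-type of any manifold with invariants $\pi,\omega,A,w$ \cite[Lemma 3]{KS}. It has $\pi_2(B)=A$ and $\pi_3(B)=0$.

Write $\Omega_j(d)$ and $\wt\Omega_j(d)$ for the bordism groups of $B(d)$ and of its universal cover. We write $R$ for the complex $0\to R$, write $A$ for $\iota$, and use similar notation for pairs. We twist the action of $\pi$ on $\wt\Omega_j$ by $\omega$. Then the fundamental class is equivariant, the signature and $KS$ are invariant, and the Wang sequence reads
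$$0\to(\wt\Omega_j)_\pi\to\Omega_j\to\HH(\wt\Omega_{j-1})\to0 .$$
For $x\in\Omega_5(A)$, let $\sgn_i(x)$ and $KS_i(x)$ be the signature and the Kirby--Siebenmann invariant of $F_i$. For a manifold $M$ with fundamental group $\pi$ we have $KS(M)=\sum_iKS(F_i)[g_i]$.

\begin{lemma}\label{lem:bordism}
\begin{itemize}
\item[(a)] $\wt\Omega_5(R)=0$, and the fundamental class gives an exact sequence $0\to S\to\wt\Omega_4(R)\to\Gamma_w(R)\to0$. The map $(\sgn,KS)$ is injective on $S$.
\item[(b)] $\wt\Omega_4(d,R_0)=0$, and the fundamental class identifies $\wt\Omega_5(d,R_0)$ with $D_w(d)$.
\item[(c)] There is an exact sequence
$$\HH(S)\to\Omega_5(A)\xrightarrow{\ \Theta\ }D_w(\iota)_\pi\xrightarrow{\ \hat\partial\ }\wt\Omega_4(R)_\pi .$$
The map $\Theta$ takes values in $Q(A,w)$, and $\rho\Theta$ is the fundamental class. An element $x$ is determined by $\Theta(x)$ and the numbers $\sgn_i(x)$ and $KS_i(x)$. If $M\to B$ is $3$-connected, then $\Theta[M]=\theta(M)$.
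\end{itemize}
\end{lemma}

\begin{proof}
(a) For a torsion free group $R$, it is shown in both categories in \cite[proof of Theorem 4]{KS} that $\wt\Omega_5(R)=0$, and that an element of $\wt\Omega_4(R)$ is determined by its fundamental class, signature and Kirby--Siebenmann invariant. In the Atiyah--Hirzebruch spectral sequence used there, the only possible differential on $H_4(K(R))$ is the dual of $Sq^2+w$. Its kernel is $\Gamma_w(R)$.

(b) By Lemma \ref{lem:homology}(a), the Thom spectrum of the pair is $2$-connected and has homology $R_1,0,D(d)$ in degrees $3,4,5$. Its fourth homology with coefficients $\Z/2$ also vanishes, since $R_1$ is torsion free. So the Atiyah--Hirzebruch spectral sequence for its stable homotopy has only three terms in total degrees $4$ and $5$, namely $E^2_{5,0}=D(d)$ and $E^2_{3,1}=E^2_{3,2}=R_1/2$. The differentials $E^2_{5,0}\to E^2_{3,1}$ and $E^2_{5,1}\to E^2_{3,2}$ are dual to $Sq^2$, which the Thom isomorphism turns into $Sq^2+w$. Thus both are given by $\mu$, which is onto.

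(c) By (a), (b), \eqref{eq:vanish} and the Wang sequence, we have $\Omega_5(R)=\HH(S)$ and $\Omega_5(\iota,R)=D_w(\iota)_\pi$, and $\wt\Omega_4(R)_\pi$ embeds in $\Omega_4(R)$. So the sequence is that of the pair $(B,B(R))$. Comparison with the homology sequence gives the assertions about $Q(A,w)$ and $\rho\Theta$. By (a), the numbers $\sgn_i$ and $KS_i$ detect $\HH(S)\subset S^n$.

Finally, let $M\to B$ be $3$-connected and take $d$ from Lemma \ref{lem:middle}. The map $M\to P(\iota)$ factors up to homotopy through $M\to P(d)$, and $B(d)$ is the pullback of $B$. So $[M]$ lifts to $\Omega_5(d)$. The image of this lift in $\Omega_5(d,R_0)=D_w(d)_\pi\subset D(d)_\pi$ is the homology class of $M$. By naturality $\Theta[M]=\theta(M)$.
\end{proof}

We need the following facts about $\Lambda$. The Whitehead group of $\pi$ is trivial \cite{Stallings}. The surgery groups are obtained from those of $\Z$, with either orientation character \cite{Shaneson}, \cite[\S13A]{Wall}, by Cappell's Mayer--Vietoris sequence for free products without $2$-torsion \cite{Cappell}. The result is as follows.
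\begin{itemize}
\item[(L6)] $L_6(\pi,\omega)\cong\Z/2$, detected by the Arf invariant.
\item[(L5)] If at most one $g_i$ reverses the orientation, then $L_5(\pi,\omega)$ is generated by the images of the groups $L_5(\langle g_i\rangle)\cong\Z$ with $\omega(g_i)=1$. Each of these is generated by the obstruction of $S^1\times|E_8|\to S^1\times S^4$, where $|E_8|$ is Freedman's manifold.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (b) and (c) follow from (a) and Lemma \ref{lem:shear}. The condition in (a) is necessary by Lemma \ref{lem:middle}.

For the converse, identify the two data by $(\alpha,\beta)$. Lift the maps $M_j\to P(A)$ to $B$-structures compatible with the local orientations. The classes $[M_0],[M_1]\in\Omega_5(A)$ have the same $\Theta$ and the same $KS_i$ by hypothesis, and the same $\sgn_i$ by Lemma \ref{lem:sign}. By Lemma \ref{lem:bordism} there is a $B$-bordism $W$ between them. The remaining step is Kreck's theorem \cite{Kreck}, applied as in \cite{KS}. We recall the argument to show that it uses neither orientability nor any hypothesis on $A$.

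By surgery below the middle dimension we make $W\to B$ $3$-connected. Then the inclusions $M_j\to W$ are isomorphisms on $\pi_1$ and $\pi_2$. By duality, the $\Lambda$-homology of $(W,M_j)$ is a stably free module concentrated in degree $3$, and $\pi_3(W)$ maps onto it. The pairing between $H_3(W,M_0)$ and $H_3(W,M_1)$ is unimodular. Hence both modules are the quotient of $\pi_3(W)$ by the radical of the intersection form.

After taking connected sums with $S^3\times S^3$, this quotient is free. Represent a basis by immersed $3$-spheres. Their normal bundles are trivial, since $\pi_2(SO(3))=0$. Their intersection and self-intersection numbers define an element of $L_6(\pi,\omega)$. If it is nonzero, add one more $S^3\times S^3$ and give each of its two factor spheres one double point. This changes the Arf invariant, so by (L6) we may assume that the element is zero.

As in \cite[Chapter 5]{Wall}, after further stabilization a basis of a lagrangian is represented by disjoint embedded spheres, and surgery on them turns $W$ into an $h$-cobordism. The map to $P(A)$ extends over these surgeries, because $\pi_3(P(A))=0$. The $s$-cobordism theorem now gives a diffeomorphism (homeomorphism) $M_0\to M_1$ which commutes up to homotopy with the maps to $P(A)$. After an isotopy moving the base point, it induces $(\alpha,\beta)$.
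\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boundary}]
A map as in (i) extends to the closed manifolds, which gives (ii). Given (ii), Theorem \ref{thm:main}(b) provides a diffeomorphism (homeomorphism) $\widehat M_0\to\widehat M_1$ taking each core circle to a circle homotopic to the corresponding core. In a smooth $5$-manifold, homotopic embeddings of a union of circles are isotopic. So (i) follows from the uniqueness of tubular neighbourhoods.

The topological case reduces to the smooth one by \cite{KiS}. After shrinking the tubes, remove from $\widehat M_1$ a circle which is dual to $KS$ and misses them. The complement is smoothable. The tubes can be isotoped to be smooth in it, since $S^1\times\mathbb R^4$ has only one smooth structure up to isotopy.
\end{proof}

\section{Proof of Theorems \ref{thm:real} and \ref{thm:rigid}}

We shall represent $z$ by a manifold whose $\pi_2$ is too large, and use (D) to split off the excess.

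We work in the homotopy category of finite two-term complexes. Every $\Lambda$-map between the modules $H_2$ of two such complexes is induced by a chain map. Let $\I_0$ be the ideal of morphisms which factor through a complex $0\to\Lambda^k$, and $\I_1$ the ideal of those which factor through a complex $\Lambda^k\to0$. Duality interchanges these ideals, and $\I_0\I_1=\I_1\I_0=0$ for degree reasons.

A morphism which vanishes on $H_2$ is homotopic to one with $f_0=0$. So $\I_1$ consists exactly of the morphisms which vanish on $H_2$. It follows that $\I=\I_0+\I_1$ consists of the morphisms $f$ for which $H_2(f)$ factors through a free module. We write $\equiv$ for congruence modulo $\I$. The quotient by $\I$ is the stable module category of \cite{AB}.

\begin{lemma}\label{lem:stable}
Let $C$ be a finite two-term complex $d$ with cokernel $A$, and let $(\psi,\varphi)$ represent $z\in H_5(P(A);\Z^\omega)$. Then \textup{(D)} holds if and only if $\Phi\colon C^\dagger\to C$ is invertible modulo $\I$.
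\end{lemma}

\begin{proof}
We have $H^2(P(A);V)=\Hom_\Lambda(A,V)$. Since $\pi$ is free and $H_3(K(A))=0$, we also have $H_3(P(A);V^\omega)=\operatorname{Tor}_1^\Lambda(A,V^\omega)$. This is the quotient of
$$H_3((C\otimes V)_\pi)=\Hom_\Lambda(\coker d^*,V)$$
by the image of $(\ker d\otimes V)_\pi$, that is, by the maps which factor through a free module. By Lemma \ref{lem:homology}(c), the cap product is composition with $H_2(\Phi)\colon\coker d^*\to A$, up to sign. It is therefore onto if $\Phi$ is invertible modulo $\I$.

Conversely, apply (D) to the identity of $V=\coker d^*$. This gives $\Psi\colon C\to C^\dagger$ with $\Psi\Phi\equiv1$. Dualizing and using $\Phi^\dagger=-\Phi$, we get $\Phi(-\Psi^\dagger)\equiv1$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $E$ and $C$ be finite two-term complexes, and let $\Phi\colon E^\dagger\to E$ be an equivalence with $\Phi^\dagger=-\Phi$. Let $f\colon E\to C$ be onto on $H_2$, and suppose that $f\Phi f^\dagger$ is invertible modulo $\I$. Then there is a splitting $E\simeq E'\oplus E''$ into finite two-term complexes such that $\Phi$ is diagonal and $H_2(E'')=\ker H_2(f)$.
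\end{lemma}

\begin{proof}
Let $\Psi$ be an inverse of $f\Phi f^\dagger$ modulo $\I$, so that $\Psi^\dagger\equiv-\Psi$. Put $t_0=\Phi f^\dagger\Psi\colon C\to E$. The map $1-H_2(ft_0)$ factors through a free module. So it has a lift along the surjection $H_2(f)$ which also factors through a free module. Adding this lift to $t_0$ gives $t\equiv t_0$ with $H_2(ft)=1$. Put $p=tf$. Then $H_2(p)$ is idempotent, and its kernel is $\ker H_2(f)$.

The ring of endomorphisms of $E$ has the involution $\hat u=\Phi u^\dagger\Phi^{-1}$, which interchanges $\I_0$ and $\I_1$. From $p\equiv\Phi f^\dagger\Psi f$ we get $\hat p\equiv p$. Write $p-\hat p=u_0+u_1$ with $u_j\in\I_j$, and put
$$p_1=p-u_1=\hat p+u_0 .$$
Both $p_1$ and $\hat p_1$ are congruent to $p$ modulo $\I_1$, and to $\hat p$ modulo $\I_0$. Moreover $p^2-p\in\I_1$ and $\hat p^2-\hat p\in\I_0$. Hence $p_1$ is a self-adjoint idempotent modulo the ideal $\I_0\cap\I_1$, whose square is zero. Put $p_2=p_1\hat p_1$ and $p_3=3p_2^2-2p_2^3$. Then $p_3$ is a self-adjoint idempotent with $H_2(p_3)=H_2(p)$.

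Idempotents split in the homotopy category of bounded complexes of finitely generated projective modules \cite{BN}. Let $E'$ and $E''$ be the images of $p_3$ and $1-p_3$. By the fact stated before Lemma \ref{lem:middle}, they can be taken to be finite two-term complexes. The equation $p_3\Phi=\Phi p_3^\dagger$ says that $\Phi$ is diagonal.
\end{proof}

From now on bordism groups are topological. We can always choose the basis of $\pi$ so that at most one $g_i$ reverses the orientation.

\begin{proposition}\label{prop:surgery}
Choose such a basis. Let $A$ be finitely presented, and let $x\in\Omega_5(A)$ have a fundamental class $z$ satisfying \textup{(D)}. Then there are a closed topological manifold $M$ with datum $(\pi,\omega,A,w,z)$ and integers $k_i$ such that the hypersurfaces $F_i$ of $M$ satisfy
$$\sgn F_i=\sgn_i(x)+8k_i,\qquad KS(F_i)=KS_i(x)+k_i\bmod2 .$$
\end{proposition}

\begin{proof}
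By surgery on $0$- and $1$-spheres, represent $x$ by a map $Y\to B$ which is an isomorphism on $\pi_1$ and onto on $\pi_2$. Write $C_*(\wt Y)\simeq G\oplus E\oplus G^\dagger$ as in Lemma \ref{lem:middle}, with duality map $\Phi$ on $E$. Let $C$ be a finite two-term complex with cokernel $A$, and lift $\pi_2(Y)\to A$ to $f\colon E\to C$. Then $f\Phi f^\dagger$ is the map \eqref{eq:Phi} for a representative of $z$. By Lemmas \ref{lem:stable} and \ref{lem:split} we have $E\simeq E'\oplus E''$, where $\Phi$ is diagonal and $H_2(E'')=\ker(\pi_2(Y)\to A)$.

We realize the mapping cone of $E''\to C_*(\wt Y)$ by attaching cells to $Y$. The basis of $E''$ in degree $2$ gives elements of $H_2(\wt Y)=\pi_2(Y)$. Attach $3$-cells along them to obtain $Y'$. The basis in degree $3$ gives $3$-cycles in $\wt Y'$. Since $\wt Y'$ is simply connected, the Hurewicz map $\pi_3(Y')\to H_3(\wt Y')$ is onto, and we can attach $4$-cells along these classes. The result $X$ is homotopy equivalent to a finite complex, and
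$$C_*(\wt X)\simeq G\oplus E'\oplus G^\dagger,$$
with $Y\to X$ inducing the projection. As the duality map of $Y$ is diagonal, $X$ is a Poincar\'e complex whose fundamental class is the image of $[Y]$.

The map $Y\to B$ extends over the $3$-cells, because $H_2(E'')$ maps to zero in $A$. It extends over the $4$-cells, because $\pi_3(B)=0$. The extension $X\to B$ is an isomorphism on $\pi_1$ and $\pi_2$, and it sends $[X]$ to $z$. It also provides a stable bundle $\eta$ over $X$ extending the normal bundle $\nu_Y$. So $Y\to X$ is a normal map of degree one.

We now remove its surgery obstruction. For $\omega(g_i)=1$, choose $S^1\times D^4\subset Y$ representing $g_i$, on which the map to $B\pi$ is the projection onto the $i$-th circle. Replace $D^4$ by a punctured connected sum of copies of $\pm|E_8|$, of signature $8k_i$. The new manifold has a normal map to $Y$ with target bundle $\nu_Y\oplus c^*\zeta$. Here $c\colon Y\to S^4$ is the collapse map of the framed circle, and $\zeta$ is a fibre homotopically trivial bundle. The map $c$ extends over $X$, since the cells of $(X,Y)$ have dimension at most $4$. So the composite to $X$ is a normal map with target bundle $\eta\oplus c^*\zeta$, which has the same $w_1$ and $w_2$ as $\eta$.

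Surgery obstructions add under composition \cite[Part II]{Ranicki}. By (L5) we can therefore choose the $k_i$ so that the obstruction vanishes, with $k_i=0$ if $\omega(g_i)=-1$. Surgery gives a homotopy equivalence $M\to X$, and $M$ has the required datum. The replacement added $k_i|E_8|$ to $F_i$, and a normal bordism does not change the oriented bordism class of $F_i$. This gives the two formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
For a manifold $M$, conditions (F) and (W) follow from Lemmas \ref{lem:middle} and \ref{lem:homology}(b). The map $M\to P$ is $3$-connected, so it is an isomorphism on $H^2$ and onto on $H_3$, for any coefficients. Thus (D) follows from Poincar\'e duality.

Conversely, assume (F), (W) and (D). By Lemma \ref{lem:homology}(b), $z=\rho\theta$ for some $\theta\in Q(A,w)$. By Lemma \ref{lem:bordism}(c) and Proposition \ref{prop:surgery}, it suffices to prove that $\hat\partial\theta=0$. Lift $\theta$ to $\wt\theta\in D_w(\iota)=\wt\Omega_5(\iota,R)$, and write
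$$\partial\wt\theta=\sum_i(\omega(g_i)g_i-1)\tau_i,\qquad\tau_i\in\Gamma_w(R).$$
Choose lifts $\hat\tau_i\in\wt\Omega_4(R)$ of the $\tau_i$. The class $\hat\partial\wt\theta\in\wt\Omega_4(R)$ is represented by an oriented boundary, so its signature and $KS$ vanish. The element $\hat\partial\wt\theta-\sum_i(\omega(g_i)g_i-1)\hat\tau_i$ thus lies in $S$ and has $KS=0$. By Lemma \ref{lem:bordism}(a) it is zero, and hence $\hat\partial\theta=0$, provided that
\begin{equation}\label{eq:need}
\sum_i(\omega(g_i)-1)\sgn\hat\tau_i=0 .
\end{equation}
This proves existence when $\omega$ is trivial.

Suppose that $\omega$ is nontrivial, and let $\pi^+=\ker\omega$. We regard chains of the finite graph $\tree/\pi^+$ with coefficients in a module as $\pi^+$-equivariant functions on the vertices or edges of $\tree$. The transfer $\theta^+$ of $\theta$ to $\pi^+$ is represented by the $0$-chain $g\mapsto\omega(g)g\wt\theta$. The image of this chain under $\partial$ is the boundary of the $1$-chain $\tau^+(ge_i)=\omega(g)g\tau_i$. The transferred datum satisfies (F) and (W), and it satisfies (D) by Shapiro's lemma. By the orientable case it belongs to a manifold $M^+$. By Lemma \ref{lem:shear} we may assume that $\theta(M^+)=\theta^+$.

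Consider the hypersurfaces $F_e$ in the universal cover of $M^+$. Since $\wt\Omega_4(\iota,R)=0$, we can choose, $\pi^+$-equivariantly, bordisms over $\wt B$ from the $F_e$ to manifolds $F_e'$ over $\wt B(R)$. Attach these bordisms to the pieces lying over the vertices of $\tree$. This gives a second $0$-chain with coefficients in $D_w(\iota)$ which represents $\Theta[M^+]=\theta^+$. Its image under $\partial$ is the boundary of the $1$-chain $e\mapsto[F'_e]\in\Gamma_w(R)$. The two $0$-chains are homologous, and $H_1(\pi^+;\Gamma_w(R))=0$. Therefore
$$\tau^+(e)-[F'_e]\in\partial D_w(\iota)\qquad\text{for every edge }e .$$
This has two consequences. First, $\hat\partial D_w(\iota)$ consists of classes of signature zero, so we can choose $\hat\tau_i$ with $\sgn\hat\tau_i=\sgn F_{e_i}$. Second, $F_e$ and $\tau^+(e)$ have the same image in $H_4(K(A))$, so Lemma \ref{lem:sign} gives $\sgn F_{g_ie_i}=\omega(g_i)\sgn F_{e_i}$. The piece over the base vertex has boundary $\sum_i(F_{g_ie_i}-F_{e_i})$, and the signature of a boundary is zero. This is \eqref{eq:need}, so existence holds in general.

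It remains to determine $KS$. Let $M$ realize the datum. If $w=0$, then $F_i$ is spin. So its signature $s_i$ is divisible by $8$, and $KS(F_i)=s_i/8\bmod 2$ \cite{KiS,FQ}.

If $w\ne0$, choose an element of $R$ on which $w$ is nonzero. It defines a map $\mathbb{CP}^\infty\to K(R)$, and hence classes in $\wt\Omega_4(R)$ represented by $\mathbb{CP}^2$ and by Freedman's non-smoothable manifold of the same homotopy type. Their difference $u$ lies in $S$ and has signature $0$ and $KS=1$. By Lemma \ref{lem:bordism}(a), $u$ is $\pi$-invariant and $2u=0$. So $(\kappa_iu)_i$ lies in $\HH(S)$ for all $\kappa_i\in\Z/2$. Apply Proposition \ref{prop:surgery} to $x=[M]+(\kappa_iu)_i$. The resulting manifold $M'$ has the same datum as $M$, so Lemma \ref{lem:sign} forces all $k_i$ to vanish. Hence $KS(M')=KS(M)+\sum_i\kappa_i[g_i]$, and every value occurs.

The last assertion follows because a $5$-manifold is smoothable exactly when $KS=0$ \cite{KiS}.
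\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The map $f$ induces an isomorphism of the fundamental data. If $w_2=0$, this isomorphism respects $KS$ by Theorem \ref{thm:real}. Now apply Theorem \ref{thm:main}(b).
\end{proof}

\section{Appendix}

The first example shows that the statement of Kreck and Su becomes false if the hypothesis on torsion is simply omitted. The second shows that $\theta$ cannot be dropped from Theorem \ref{thm:main}(a) for any $n\geq2$. In both, $\omega$ and $w$ are trivial.

\begin{eg}\label{eg:milnor}
Let $\pi=\langle t\rangle$. For $c=1,2$ put
$$d_c=\begin{pmatrix}0&5\\-5&c(t-t^{-1})\end{pmatrix},\qquad\psi=0,\qquad\varphi=1 .$$
Then \eqref{eq:cycle} and \eqref{eq:wu} hold, and $\Phi$ is an isomorphism. The cokernel $A_c$ has generators $a_1,a_2$ and relations $5a_2=0$ and $5a_1+ca_2(t-t^{-1})=0$. It is annihilated by $25$, so $s_1=0$. By Lemma \ref{lem:stable} and Theorem \ref{thm:real}, the datum belongs to a smooth spin manifold $M_c$. The assignment $a_1\mapsto a_1$, $a_2\mapsto2a_2$ is an isomorphism $A_1\to A_2$, and $\Hom(A_c,\Q)=0$. So $M_1$ and $M_2$ have isomorphic generalized Milnor pairings.

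The obvious lift of $(0,1)$ to $D(d_c)$ has boundary $c(1+T)(a_2t\otimes a_2-a_2t^{-1}\otimes a_2)$. This equals $\tau t-\tau$ for $\tau=c(1+T)(a_2\otimes a_2t^{-1})$. Hence $\sigma_1$ is the image of $\pm\tau$. Let $u$ generate $H^1(M_c;\Z)$. For $\chi\in H^2(M_c;\Z/5)=\Hom_\Lambda(A_c,\Z/5)$ we get
$$\langle u\cup\chi\cup\chi,[M_c]\rangle=\pm2c\,\chi(a_2)^2 .$$
The set of values is $\{0,\pm2\}$ for $c=1$ and $\{0,\pm1\}$ for $c=2$. So $M_1$ and $M_2$ are not homotopy equivalent.
\end{eg}

\begin{eg}\label{eg:secondary}
Let $n\geq2$, and let $\pi$ act on $V=(\Z/2)^4$ through a surjection onto $Sp_4(\Z/2)\cong S_6$. We first show that $\rho$ is not injective on $Q(V,0)$.

Write $V=R/N$. Let $H=H_5(K(V))$ be the kernel of $\partial$ on $D(\iota)$, and put $H'=H\cap D_0(\iota)$. As abelian groups these can be computed from the presentation $2\colon\Z^4\to\Z^4$. There, $(\psi,\varphi)\mapsto\varphi\bmod2$ identifies $H$ with the symmetric matrices over $\Z/2$. It takes $q(a)$ to $aa^*$ and $\mu$ to the diagonal. So there is an exact sequence $0\to H'\to H\to V\to0$, in which $H'$ is the exterior square of $V$, generated by the elements $a\wedge a'$. Since $D_0(\iota)/H'$ embeds in $\Gamma(R)$, the map $H'_\pi\to D_0(\iota)_\pi$ is injective by \eqref{eq:vanish}.

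If $\rho$ were injective, then $H'_\pi\to H_\pi$ would be injective. The symplectic form, which is an invariant linear form on $H'$, would then extend to an invariant linear form $\ell$ on $H$. By \eqref{eq:q}, $\ell\circ q$ would be an invariant quadratic refinement of the symplectic form. As $Sp_4(\Z/2)$ is transitive on nonzero vectors, $\ell\circ q$ would be constant on them. The symplectic form would then be constant on pairs of distinct nonzero vectors, which is false.

Now let $d_V$ be a finite presentation matrix of the $\Lambda$-module $V$, and put
$$d=\begin{pmatrix}d_V&0\\0&d_V^*\end{pmatrix},\qquad\psi=0,\qquad\varphi=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Again \eqref{eq:cycle} and \eqref{eq:wu} hold, and $\Phi$ is an isomorphism. Here $A=V\oplus\coker d_V^*$. The class projects to zero over the second summand and $V$ is finite, so all $s_i$ vanish. By Theorem \ref{thm:real} the datum belongs to a smooth spin manifold $M$. Since $V$ is a retract of $A$, the map $\rho$ is not injective on $Q(A,0)$. Lemma \ref{lem:shear} therefore gives an automorphism $\gamma$ of $A$ which fixes $z$ and moves $\theta(M)$. The automorphism $(1,\gamma)$ of the fundamental datum is not induced by any homotopy equivalence of $M$ which preserves the orientation.
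\end{eg}

\end{document}
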